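\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}
\newcommand{\bal}{\operatorname{bal}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title{Sandwiching Random Regular Graphs and Hypergraphs at the Hitting Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the random $k$-graph process on $n$ vertices, let $\G^-$ be the last $k$-graph of maximum degree at most $d$ and $\G^+$ the first of minimum degree at least $d$. For $k=2$ and every $d$ we couple the process with the random $d$-regular graph $\R(n,d)$ so that $\G^-\subset\R(n,d)\subset\G^+$ with probability tending to one. This proves a conjecture of Behague, Il'kovi\v{c} and Montgomery. For $k\ge3$ and $C\log n\le d\le\binom{n-1}{k-1}-C\log n$ we obtain each of the two inclusions. In this range they can be had together when $d\le n^{2-c}$, and the exponent $2$ cannot be raised. We also obtain the embedding theorem of Dudek, Frieze, Ruci\'nski and \v{S}ileikis with the optimal error term, and the Kim--Vu sandwich for hypergraphs.
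\end{abstract}

\section{Introduction}
\subsection{Background}
Fix $k\ge2$. A \emph{$k$-graph} is a family of $k$-subsets of $V=[n]$. We write $\R(n,d)$ for a uniformly chosen $d$-regular $k$-graph, always with $k\mid nd$, and put
\[
D=\binom{n-1}{k-1},\qquad p=\frac dD,\qquad d^*=\min\{d,D-d\}.
\]
Give every $k$-set $e$ an independent uniform \emph{label} $U_e\in[0,1]$ and let $\G_q=\{e:U_e\le q\}$. Then $\G_q$ is the binomial random $k$-graph, $(\G_q)_q$ is the random $k$-graph process, and its first $m$ edges form the uniform model $\G(n,m)$. The abbreviation \emph{a.a.s.} means with probability $1-o(1)$ as $n\to\infty$, and $a_n\ll b_n$ means $a_n=o(b_n)$.

Kim and Vu \cite{KV} conjectured that, for $k=2$ and $d\gg\log n$, the graph $\R(n,d)$ can a.a.s.\ be placed between two binomial graphs of density $(1+o(1))p$. Dudek, Frieze, Ruci\'nski and \v{S}ileikis \cite{DFRS} proved the lower inclusion for all $k$ and $\log n\ll d\ll n^{k-1}$. Their coupling gives $\G(n,(1-\gamma)nd/k)\subset\R(n,d)$ a.a.s.\ whenever
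\begin{equation}\label{eq:old}
C\big((d/n^{k-1}+(\log n)/d)^{1/3}+1/n\big)\le\gamma<1 .
\end{equation}
For graphs, the upper inclusion was obtained in successively wider ranges by Gao, Isaev and McKay \cite{GIM1}, by Klimo\v{s}ov\'a, Reiher, Ruci\'nski and \v{S}ileikis \cite{KRRS}, and again by Gao, Isaev and McKay \cite{GIM2}. Behague, Il'kovi\v{c} and Montgomery \cite{BIM} then proved the whole conjecture. Gao, Isaev and P\'erez-Gim\'enez \cite{GIP} treated very small and very large degrees. For instance, they embedded $\R(n,d)$ in $\G_{(1+\eps)(\log n)/n}$ for $d\ll\log n$ and even $n$. We know of no extension of the two-sided theorem to $k\ge3$.

There is an evident limit to all such results. Let $\G^-$ be the last $k$-graph of the process with maximum degree at most $d$, and $\G^+$ the first with minimum degree at least $d$. No $k$-graph after $\G^-$ fits into a $d$-regular one, and none before $\G^+$ contains one. Behague, Il'kovi\v{c} and Montgomery \cite[Conjecture 1.3]{BIM} conjectured that for graphs this limit is attained.

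\subsection{The Main Results}
Our first theorem confirms their conjecture.

\begin{theorem}\label{thm:graph}
Let $k=2$ and $1\le d=d(n)\le n-1$. The graph $\R(n,d)$ can be coupled with the process so that a.a.s.\ $\G^-\subset\R(n,d)\subset\G^+$.
\end{theorem}

For hypergraphs each half survives, but at large degrees the two halves are in conflict.

\begin{theorem}\label{thm:hit}
For every $k\ge2$ there is a constant $C$ such that the following holds when $d^*\ge C\log n$.
\begin{enumerate}[(i)]
\item There is a coupling in which a.a.s.\ $\G^-\subset\R(n,d)$.
\item There is a coupling in which a.a.s.\ $\R(n,d)\subset\G^+$.
\item If $d^*\le n^{2-c}$ for a constant $c>0$, then one coupling gives both inclusions.
\item If $d^*\gg n^2/\log n$, then a.a.s.\ no $d$-regular $k$-graph lies between $\G^-$ and $\G^+$.
\end{enumerate}
\end{theorem}

The conflict is too small to be seen at the level of densities. Put
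\[
\sigma=\sqrt{2p(1-p)(\log n)/D}.
\]

\begin{theorem}\label{thm:sharp}
For every $k\ge2$ and $\eps\in(0,1)$ there is a constant $C$ such that, for $d^*\ge C\log n$, there is a coupling in which a.a.s.
\[
\G_{p-(1+\eps)\sigma}\subset\R(n,d)\subset\G_{p+(1+\eps)\sigma}.
\]
With $1-\eps$ in place of $1+\eps$, each inclusion fails a.a.s.\ in every coupling.
\end{theorem}

Thus \eqref{eq:old} can be replaced by $\gamma\ge(1+\eps)\sqrt{2(1-p)(\log n)/d}$, and the constant $2$ is best possible. We do not settle the hitting time problem for $k\ge3$ and $d^*<C\log n$; see Section~\ref{sec:concluding}.

\subsection{Comparison with Earlier Proofs}
As in \cite{DFRS}, we reveal the edges of $\R(n,d)$ in random order and show that the next edge is nearly uniform. From \cite{BIM} we borrow the observation that a very likely property of $\R(n,d)$ is shared by most completions of its revealed part. Most of our estimates come from redistributing edges between two vertices, as in Cook's shuffling \cite{Cook}. The others use switchings in the style of McKay and Wormald \cite{MW}.

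Three further ideas are needed. First, once the degree of a vertex begins to deviate, we reveal all its edges at once. This prevents the deviations of different vertices of an edge from adding up, and gives the sharp constant. Second, we cover the last few edges by the spread theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}. Hence, unlike in \cite{BIM,GIM2}, no regular subgraphs of a sparse host have to be counted. Third, we couple the stars of a small prescribed set of vertices exactly. We then exchange labels so that these vertices become the ones that determine the hitting times.

\subsection{Structure of the Paper}
Section~\ref{sec:thm} states the central Lemma~\ref{lem:key} and derives Theorems~\ref{thm:hit} and~\ref{thm:sharp} from it. Section~\ref{sec:prep} defines the exposure and describes its typical course, and Section~\ref{sec:key} proves the lemma. Section~\ref{sec:graph} deals with graphs of degree $O(\log n)$, which completes the proof of Theorem~\ref{thm:graph}.

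\section{Proofs of Theorems \ref{thm:hit} and \ref{thm:sharp}}\label{sec:thm}
Write $R=\R(n,d)$. Replacing $U_e$ by $1-U_e$ and $R$ by its complement interchanges the two inclusions, so \emph{from now on $p\le1/2$}.

We use the Chernoff, Bernstein and Hoeffding bounds freely, also for hypergeometric variables. A \emph{read-$k$ sum} is a sum of $[0,1]$-valued functions of independent variables, in which each variable affects at most $k$ summands. For nonnegative functions $Y_i$ with this dependence structure, Finner's inequality \cite{Fin} says that $\E\prod Y_i\le\prod(\E Y_i^k)^{1/k}$. So read-$k$ sums obey the Chernoff bounds with the exponent divided by $k$.

Let $\deg_q(v)$ be the degree of $v$ in $\G_q$, and put
\[
s=\sqrt{d\log n},\quad I=[p-5\sigma,p+5\sigma],\quad q_v=p+\frac{d-\deg_p(v)}D,\quad z_v=\frac{q_v-p}\sigma .
\]
We call $z_v$ the \emph{level} of $v$. Note that $s\le\sigma D\le\sqrt2s$ and $\log n\le s/\sqrt C$. If $C$ is large in terms of $\eps$, the standard estimates for the binomial distribution give, for $0\le z\le2$,
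\begin{equation}\label{eq:tails}
\Prob(z_v\ge z),\ \Prob(z_v\le-z)=n^{-z^2\pm\eps},\qquad \Prob(|z_v|=z)\le n^{-z^2+\eps}/\sqrt d .
\end{equation}
Chernoff's bound on a grid of mesh $1/D$ shows that a.a.s.
\begin{equation}\label{eq:linear}
\deg_q(v)=d+(q-q_v)D+O(\sqrt{s\log n})\qquad\text{for all }v\in V,\ q\in I .
\end{equation}
The number of vertices with level in a given range is a read-$k$ sum. Hence a.a.s.\ both $\max z_v$ and $-\min z_v$ are $1\pm2\eps$. Let $p^-$ be the smallest label outside $\G^-$ and $p^+$ the largest label in $\G^+$. By \eqref{eq:linear}, a.a.s.
\begin{equation}\label{eq:hit}
p^-=p-(1\pm3\eps)\sigma,\qquad p^+=p+(1\pm3\eps)\sigma .
\end{equation}

Let $\Bc_b$ be the family of $k$-sets whose least element is $b$.

\begin{lemma}\label{lem:key}
For every $k\ge2$ and $\eps>0$ there is a constant $C$ with the following property. If $C\log n\le d\le D/2$ and $A=[a]$ with $0\le a\le n^{1/10}$, then $R$ can be coupled with the labels so that a.a.s.:
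\begin{enumerate}[(a)]
\item for each $b\in A$, the members of $R\cap\Bc_b$ have smaller labels than the other members of $\Bc_b$;
\item every $k$-set $e$ has an \emph{owner} $v\in e$, equal to $\min e$ if $e$ meets $A$, such that
\[
e\in R\ \Rightarrow\ U_e\le q_v+\eps\sigma,\qquad e\notin R\ \Rightarrow\ U_e>q_v-\eps\sigma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Use Lemma~\ref{lem:key}(b), the bound on $\max|z_v|$ and \eqref{eq:hit}, all with $\eps/4$ in place of $\eps$.
\end{proof}

To reach the hitting times we shall alter the labels. The next lemma says when this is allowed.

\begin{lemma}\label{lem:surgery}
Let $\mathbf y(U)$ be a function of the labels with finitely many values. For each fixed value $\mathbf y$, let $\psi_{\mathbf y}$ be a possibly randomized map which preserves the law of $U$. Put $U''=\psi_{\mathbf y(U)}(U)$ and suppose that a.a.s.\ $\mathbf y(U'')=\mathbf y(U)$. Then the laws of $U''$ and $U$ are at total variation distance $o(1)$.

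Moreover, if an isomorphic copy of $R$ a.a.s.\ satisfies one or both of the inclusions of Theorem~\ref{thm:hit} with respect to $U''$, then there is a coupling of $\R(n,d)$ with the process in which the same inclusions hold a.a.s.
\end{lemma}

\begin{proof}
For every measurable set $\Fc$ of labellings,
\[
\Prob\big(U''\in\Fc,\ \mathbf y(U'')=\mathbf y(U)\big)\le\sum_{\mathbf y}\Prob\big(\psi_{\mathbf y}(U)\in\Fc,\ \mathbf y(\psi_{\mathbf y}(U))=\mathbf y\big)=\Prob(U\in\Fc).
\]
This gives the first assertion. For the second, apply one independent uniform permutation of $V$ to both $U''$ and the copy of $R$. The copy becomes exactly uniform, and the labels can be coupled so as to agree a.a.s.\ with independent uniform ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hit}(i)--(iii)]
Take $c=1$, except in (iii) with $d>n$, where we may assume $c\le 1$. In the exceptional case any bound $d\ge C\log n$ is automatic, so $C$ will depend on $k$ only. In (i) and (ii) we may assume $d>n^{1/5}$, since (iii) covers the rest. Let $\kappa=c/20$ and $J=\lceil\kappa^{-2}\rceil$. Choose $\alpha$ small in terms of $J$, and $\eps$ small in terms of $\alpha$.

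\medskip\noindent\emph{Selection.} Let $a=\lceil n^\alpha\rceil$ in (i) and (ii), and $a=2\lceil n^\alpha\rceil$ in (iii). Take the coupling of Lemma~\ref{lem:key}. Fix a partition $V=V_0\cup\dots\cup V_J$ with $V_0=A$ and $|V_i|=\lfloor n^{i/J}\rfloor$ for $0<i<J$. Put $y_{0,j}=j$. For $i\ge1$ let $y_{i,1},\dots,y_{i,a}$ be the following vertices of $V_i$:
\begin{itemize}
\item in (i), those of lowest level, in increasing order of level;
\item in (ii), those of highest level, in decreasing order of level;
\item in (iii), the $a/2$ lowest followed by the $a/2$ highest, ordered likewise.
\end{itemize}
Ties are broken by the order of $V$. The vertices $y_{i,j}$, $0\le i\le J$, are \emph{selected}. For $y=y_{i,j}$ put $y^*=y_{i-1,j}$, with $i$ taken modulo $J+1$.

Order the selected vertices lexicographically by $(i,j)$. The \emph{block} of $y$ consists of the $k$-sets whose first selected vertex is $y$, padded to size $D$ by \emph{dummies} with independent uniform labels. A \emph{candidate} is a vertex of $A$ or a vertex $v\in V_i$ with $z_v^2\ge i/J-2\alpha$. Put $\Delta=0$ if $d\le n^{1/5}$, and $\Delta=sn^{-1/30}$ otherwise.

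\begin{claim}\label{clm:select}
A.a.s.\ the following hold.
\begin{enumerate}[(a)]
\item A selected $y\in V_i$, $i\ge1$, has $i/J-1.1\alpha\le z_y^2\le i/J+\alpha$, and $z_y<0$ exactly if $y$ was selected as one of the lowest. Each $y\in A$ has $z_y^2\le2\alpha$. On each side from which we select, all vertices with $|z_v|\ge1-\alpha/3$ are selected.
\item For selected $y$ and $q\in I$, the block of $y$ has $\deg_q(y)\pm\Delta$ labels in $[0,q]$, and at most $\Delta$ of its dummies have labels in $I$. Each vertex $v$ lies in at most $\eps s$ sets that have a label in $I$ and contain a selected vertex other than $v$. For a candidate $v$ this number is at most $\Delta$.
\item Distinct candidates $u,v\in V_i$, $i\ge1$, satisfy $|\deg_p(u)-\deg_p(v)|\ge100\Delta$.
\item In (iii), no set with label in $I$ contains a candidate together with another vertex $v$ which is a candidate or has $|z_v|\ge1-3\kappa$.
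\end{enumerate}
\end{claim}

\begin{proof}
Part (a) follows from \eqref{eq:tails}, Markov's inequality and the concentration of read-$k$ sums.

A.a.s., for all $u\ne v$, the number of edges of $\G_p$ through both $u$ and $v$ is within $O(s/\sqrt n+\log n)\le\eps s$ of its mean. Replacing this number by its mean changes $z_u$ and $z_v$ by at most $\eps$. The two modified levels obey \eqref{eq:tails}. They are independent of each other and of the labels of the sets through both vertices. For $u\in V_i$, the modified level is within $\eps$ of the candidate range with probability at most $n^{3\alpha}/|V_i|$. It has absolute value at least $1-3\kappa-\eps$ with probability at most $n^{7\kappa-1}$.

Hence the expected number of pairs violating (d) is $O(n^{3\alpha+7\kappa}s/n)=o(1)$. The difference $\deg_p(u)-\deg_p(v)$ does not involve the sets through both vertices. So the expected number of pairs violating (c) is $O(n^{6\alpha}\Delta/\sqrt d)=o(1)$.

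For (b), suppose first that $d\le n^{1/5}$. Condition on the modified levels of $u$ and $v$, which we may take in $[-2,2]$. The edges of $\G_{2p}$ through $u$ but not $v$, and those through $v$ but not $u$, form independent families of expected size $O(d)$, symmetric in the other vertices. Thus the expected number of pairs of candidates within distance two in $\G_{2p}$ is $O(n^{6\alpha}d^2/n)=o(1)$. Also, a.a.s.\ no dummy has a label below $2p$ and no two vertices lie in more than $\log n$ common edges of $\G_{2p}$. This gives (b).

Suppose now that $d>n^{1/5}$. Apply Bernstein's inequality with a union bound over all $v$ and all sets $Q\not\ni v$ of at most $(J+1)a$ vertices. A.a.s., for all $q\in I$, the number of edges of $\G_q$ that contain $v$ and meet $Q$ is within $O(a(s/\sqrt n+\log n))=o(\Delta)$ of its mean. The same holds for the dummies of each block, which replace such sets one for one. These means vary by $O(as/n)=o(\Delta)$ over $I$, and (b) follows.
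\end{proof}

\noindent\emph{The exchange.} For every selected $y$, give the block of $y$ the set of labels of the block of $y^*$, keeping the relative order of its elements. Call the result $U'$, and write $\deg'_q$ for its degrees. Obtain $U''$ from $U'$ by renaming each selected $y$ as $y^*$. For a fixed selection these operations preserve the law of the labels.

By \eqref{eq:linear} and Claim~\ref{clm:select}(b), for $e$ in the block of $y$ and $|q-p|\le3\sigma$,
\begin{equation}\label{eq:shift}
U_e\le q\Rightarrow U'_e\le q+q_{y^*}-q_y+3\eps\sigma,\qquad U_e>q\Rightarrow U'_e>q+q_{y^*}-q_y-3\eps\sigma .
\end{equation}
Since $|q_{y^*}-q_y|\le1.1\sigma$, a label below $I$ stays below $I'=[p-1.5\sigma,p+1.5\sigma]$, and a label above $I$ stays above $I'$. So, for $q\in I'$, Claim~\ref{clm:select}(b) gives
\begin{equation}\label{eq:newdeg}
\deg'_q(y)=\deg_q(y^*)\pm4\Delta\qquad\text{for selected }y .
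\end{equation}
The degrees of the other candidates change by at most $\Delta$, and the remaining degrees by at most $\eps s$. By Claim~\ref{clm:select}(a) and (c), the selection for $U''$ is therefore the same as for $U$, and Lemma~\ref{lem:surgery} applies. From now on $p^\pm$ and $\G^\pm$ refer to $U'$. They still satisfy \eqref{eq:hit} a.a.s., and it remains to verify the inclusions for $R$ and $U'$.

Let $v$ be the owner of $e$. Put $Z_e=z_v+z_{y^*}-z_y$ if $e$ is in the block of $y$, and $Z_e=z_v$ if $e$ is in no block. By Lemma~\ref{lem:key}(b) and \eqref{eq:shift},
\begin{equation}\label{eq:cut}
e\in R\Rightarrow U'_e\le p+(Z_e+4\eps)\sigma,\qquad e\notin R\Rightarrow U'_e>p+(Z_e-4\eps)\sigma .
\end{equation}
A set with $U_e$ below $I$ is in $R$, and a set with $U_e$ above $I$ is not. Such sets violate neither inclusion.

\medskip\noindent\emph{Part (iii).} Let $e\cap A=\emptyset$ and $U_e\in I$. By \eqref{eq:hit} and \eqref{eq:cut} it suffices to show that $|Z_e|\le1-\alpha/3$. If $e$ is in no block, its owner is not selected and Claim~\ref{clm:select}(a) applies. If $e$ is in the block of its owner $y$, then $Z_e=z_{y^*}$ with $y^*\notin V_J$, and the same claim applies. Otherwise $|z_v|<1-3\kappa$ by Claim~\ref{clm:select}(d), while $|z_{y^*}-z_y|\le2\kappa$.

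Now let $b\in A$. By Claim~\ref{clm:select}(d), the sets at $b$ outside $\Bc_b$ have new labels below $I'$ if they are in $R$, and above $I'$ if not. Together with Lemma~\ref{lem:key}(a) and \eqref{eq:cut}, this shows that the edges of $R$ at $b$ are the $d$ sets at $b$ with the smallest new labels. They include all edges of $\G^-$ at $b$, and they lie in $\G^+$.

\medskip\noindent\emph{Parts (i) and (ii).} The two are symmetric, so consider (i). If $e$ is in no block, then $Z_e\ge-1+\alpha/3$. The same is true if $e$ is in the block of some $y\notin A$, because then $z_{y^*}-z_y\ge1/(3J)$. So only sets meeting $A$ can belong to $\G^-\setminus R$. Sets containing the vertex $1$ cannot, since its edges in $R$ are its first $d$ sets.

Suppose that $\Bc_b$, where $1<b\le a$, contains a set of $\G^-\setminus R$. Then $R\cap\Bc_b\subset\G^-$. All but $\Delta$ of the other edges of $R$ at $b$ have $U_e$ below $I$, so $\deg'_{p^-}(b)\ge d-\Delta$. But $\deg'_{p^-}(1)\le d+1$. On the other hand, $\sqrt{s\log n}=o(\Delta)$, so \eqref{eq:linear}, \eqref{eq:newdeg} and Claim~\ref{clm:select}(c) give $\deg'_{p^-}(1)-\deg'_{p^-}(b)\ge90\Delta$. This is a contradiction.
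\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hit}(iv)]
Let $u$ and $v$ be the vertices of lowest and highest level. By Claim~\ref{clm:select}(a) and (c), a.a.s.\ each of them differs in $\G_p$-degree from every other vertex by at least $100\Delta$. By \eqref{eq:linear}, $u$ has degree exactly $d$ in $\G^-$ and $v$ has degree exactly $d$ in $\G^+$. A $d$-regular $k$-graph between $\G^-$ and $\G^+$ thus uses no edge of $\G^+\setminus\G^-$ at $u$, and every such edge at $v$. By \eqref{eq:hit}, it suffices to find a set through both $u$ and $v$ with label within $\sigma/2$ of $p$.

Resample the labels of all sets through both $u$ and $v$. A.a.s.\ this changes every degree in $\G_p$ by $O(s/\sqrt n)=o(\Delta)$, because the numbers of edges through any two or three given vertices are that close to their means. So $u$ and $v$ keep their roles, and by Lemma~\ref{lem:surgery} the law of the labels changes by $o(1)$. The number of new labels within $\sigma/2$ of $p$ is binomial with mean $\Omega(s/n)\to\infty$.
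\end{proof}

\section{Preparations for the Proof of Lemma \ref{lem:key}}\label{sec:prep}
Fix a large $K=K(k)$. Choose $\delta$ small in terms of $\eps$, then $\eta$ small in terms of $\delta$ with $1/\eta$ an integer, and finally $C$ large. In this section and the next, implicit constants depend only on $k$ unless a subscript says otherwise. An event is \emph{very likely} if it fails with probability $O(n^{-20k})$. In each estimate below the exponent can be made any prescribed function of $k$, so union bounds over polynomially many events are harmless.

The letters $S,T$ denote $(k-1)$-sets, and $Tu=T\cup\{u\}$. Put $M=nd/k$ and
\[
L(u)=\{T:Tu\in R\},\qquad L(S)=\{u:Su\in R\}.
\]
For $u\ne w$, let $\Tc_{uw}$ consist of the sets $T$ that avoid $u,w$ and lie in exactly one of $L(u)$ and $L(w)$. For $\Fc\subset\Tc_{uw}$ let $\bal\Fc=|\Fc\cap L(u)|-|\Fc\cap L(w)|$. By regularity $\bal\Tc_{uw}=0$.

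A \emph{$uw$-shuffle} divides $\Tc_{uw}$ equally between $u$ and $w$ in some other way, which gives another $d$-regular $k$-graph. Given $\Tc_{uw}$ and all the other edges, the division is therefore uniform. Hence, if $\Fc\subset\Tc_{uw}$ is invariant under $uw$-shuffles, then very likely
\begin{equation}\label{eq:shuffle}
\bal\Fc=O\big(\sqrt{|\Fc|\log n}\big).
\end{equation}

\begin{claim}\label{clm:pseudo}
Very likely the following hold for all distinct $S,S'$ and distinct $u,v,v'$.
\begin{enumerate}[(a)]
\item If $Q\not\ni u$ is a singleton or an initial segment of $A$, then $O(|Q|d/n+\log n)$ edges at $u$ meet $Q$.
\item $|L(S)|=(p\pm\eta)n$ and $|L(S)\cap L(S')|=(p^2\pm\eta)n$.
\item $|L(u)\cap L(v)|=(p\pm\eta)d$ and $|L(u)\cap L(v)\cap L(v')|=(p^2\pm\eta)d$. Also $|\Tc_{uv}|\ge0.9d$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $f_u$ count the edges at $u$ that meet $Q$. By \eqref{eq:shuffle}, $f_u-f_w=O(\sqrt{(f_u+f_w)\log n})$ for all $u,w\notin Q$. Some $w\notin Q$ has $f_w=O(|Q|d/n)$, and (a) follows.

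Apply \eqref{eq:shuffle} to the members of $\Tc_{uw}$ that contain a fixed $(k-2)$-set. It shows that exchanging one vertex of $S$ changes $|L(S)|$ by $O(\sqrt{n\log n})$. The average of $|L(S)|$ is $p(n-k+1)$, so $|L(S)|=pn+o(n)$ for all $S$.

Next fix $u$, and let $\Fc$ be a family of $(k-1)$-sets depending on $R$. Suppose that, for all but $O(1)$ fixed vertices $w$, the part of $\Fc$ avoiding $u$ and $w$ is invariant under $uw$-shuffles. By \eqref{eq:shuffle},
\[
|\{T\in\Fc\cap L(u):w\notin T\}|=|\{T\in\Fc\cap L(w):u\notin T\}|+O\big(\sqrt{|\Fc|\log n}\big).
\]
Averaging over $w$ gives
\[
|\Fc\cap L(u)|=p\,|\{T\in\Fc:u\notin T\}|+o(|\Fc|)+O\big(\sqrt{|\Fc|\log n}\big).
\]
For (c), take $\Fc=L(v)$ and then $\Fc=L(v)\cap L(v')$, and use (a). For the rest of (b), take $u\in S\setminus S'$ and $\Fc=\{(S\setminus\{u\})\cup\{x\}:x\in L(S')\setminus S\}$.
\end{proof}

We now define the exposure. Give the edges of $R$ independent exponential \emph{clocks} $\xi_e$ of mean one, and put
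\[
\tau=e^{-t},\qquad r_v(t)=|\{e\in R:v\in e,\ \xi_e>t\}|.
\]
Let $t_1<t_2<t_3$ be the times at which $\tau d$ equals $\delta^2d$, $\delta s$ and $1$, respectively. The \emph{closing time} of $v\in A$ is $0$. For any other $v$ it is the first $t$, if there is one, at which
\begin{equation}\label{eq:rule}
t\le t_1\ \text{ and }\ |r_v(t)-\tau d|\ge\delta s,\qquad\text{or}\qquad t_2<t\le t_3\ \text{ and }\ r_v(t)\ge K\tau d .
\end{equation}
As the \emph{ordinary time} $t$ grows, each edge is revealed, with its clock, when $t=\xi_e$. At the closing time of a vertex $b$ we freeze $t$ and \emph{close} $b$. That is, an auxiliary time $t'$ runs upwards from $t$, and the remaining edges at $b$ are revealed when $t'=\xi_e$, until none is left. Vertices with equal closing times are closed in increasing order.

A \emph{moment} is any instant of this procedure. A vertex is \emph{open} until its closing begins. At a given moment, $G$ denotes the revealed $k$-graph, $H=R\setminus G$ the \emph{hidden} one, and $h_v$ the degree of $v$ in $H$. A \emph{completion} of $G$ is a $k$-graph disjoint from $G$ whose union with $G$ is $d$-regular.

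The rule \eqref{eq:rule} uses only revealed information. The likelihood of the history involves $H$ only through the factor $e^{-t|H|-(t'-t)h_b}$, with the second term absent in ordinary time. This factor is the same for all completions. Thus, \emph{given the history, $H$ is a uniform completion of $G$.}

Let $\Hc_{uw}$ be the family of those $T\in\Tc_{uw}$ whose edge ($Tu$ or $Tw$) is hidden, and put
\[
\rho_{uw}=|\bal\Hc_{uw}|/|\Hc_{uw}|,
\]
with $\rho_{uw}=0$ if this family is empty. For $u\notin S$, an edge of $R$ is \emph{$(S,u)$-useful} if it avoids $u$ and can be written as $Tw$ with $w\notin S$ and $Sw,Tu\notin R$.

\begin{claim}\label{clm:traj}
Very likely the following hold at all moments.
\begin{enumerate}[(a)]
\item At most $n^{1-\delta^2}$ vertices are closed by time $t_2$, and at most $2n/K$ altogether.
\item For $t\le t_3$ all $h_v\le K\tau d$. The closing of a vertex $b$ lasts $O(\log n)$, and over it $\int h_b\,dt'=O(\tau d+\log n)$.
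\item For $t\le t_2$ and open $u,w$ we have $\rho_{uw}=O(\rho)$, where $\rho=\sqrt{(\log n)/(\tau d)}$. While $A$ is being closed we may instead take $\rho=\sqrt{(ad/n+\log n)\log n}\,/d$.
\item For $t\le t_1$ and open $u$ we have $\rho_{uw}=O(\delta s/(\tau d))$ for all but $n^{1-\delta^2/5}$ open vertices $w$. There are no exceptions if $p\le\delta^2$.
\item For each $(S,u)$, the number of useful hidden edges is $\Omega(\tau M)$ for $t\le t_3$. Later it is $\Omega(|H|)$ as long as $|H|\ge\sqrt n$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) The Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas} says that the counting function of $m$ independent identically distributed variables deviates from its mean by $x$ somewhere with probability at most $2e^{-2x^2/m}$. So a vertex satisfies the first condition in \eqref{eq:rule} with probability at most $2n^{-2\delta^2}$. It satisfies the second with probability at most $1/K$, since $r_v(t)/\tau$ is a martingale. Given $R$, both counts are read-$k$ sums, and (a) follows.

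We shall also need that, very likely, for $t\le t_2$,
\begin{equation}\label{eq:few}
\text{at most $\delta^3d$ edges at an open vertex $u$ contain a vertex that is not open.}
\end{equation}
The contribution of $A$ is at most $\delta^3d/2$ by Claim~\ref{clm:pseudo}(a). Give each other vertex $v\neq u$ a weight equal to the number of edges through $u$ and $v$, divided by $\eta d$. The weights are at most $1$ and sum to at most $k/\eta$. The total weight of the vertices satisfying the first condition in \eqref{eq:rule} is a read-$k$ sum with mean $O_\eta(n^{-2\delta^2})$. It exceeds $\delta^3/(2\eta)$ with probability $O_\eta(n^{-\delta^5/(k\eta)})$. This proves \eqref{eq:few}.

(b) For $t\le t_2$, Chernoff's bound at integer times gives $r_v(t)\le2e\tau d<K\tau d$. After $t_2$ the bound on $h_v$ is enforced by \eqref{eq:rule}. All clocks are very likely $O(\log n)$. The integral is a sum of at most $K\tau d$ independent exponential variables.

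(c) Let edges keep their clocks in a $uw$-shuffle. Then the shuffle preserves the function $r_v$, and so the closing time, of every $v\ne u,w$. While $u$ and $w$ are open, membership of $T$ in $\Hc_{uw}$ is decided by the clock of $T$ and these closing times. So $\Hc_{uw}$ follows an invariant decreasing sequence of at most $2d+1$ families. The same is true of the larger family $\Hc^*_{uw}$ of all $T\in\Tc_{uw}$ with clock above $t$. Hence \eqref{eq:shuffle} applies at all moments to $\Hc_{uw}$ and to $\Hc^*_{uw}\setminus\Hc_{uw}$.

For the first bound it remains to see that $|\Hc_{uw}|=\Omega(\tau d)$. For $t\le t_1$, Claim~\ref{clm:pseudo}(c) and \eqref{eq:few} give $|\Hc_{uw}|\ge0.9\tau d-O(s)-2\delta^3d\ge0.8\tau d$. Between $t_1$ and $t_2$ nothing is closed, so the members of $\Hc_{uw}$ survive independently. As $\tau d\ge\delta\sqrt C\log n$, Chernoff's bound at unit time steps applies.

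At $t=0$ we have $\Hc^*_{uw}=\Tc_{uw}$, whose balance is $0$. Moreover $|\Hc^*_{uw}\setminus\Hc_{uw}|=O(ad/n+\log n)$ by Claim~\ref{clm:pseudo}(a). This gives the second bound.

(d) By \eqref{eq:shuffle} and \eqref{eq:few}, $\bal\Hc_{uw}=\bal\Hc^*_{uw}+O(\delta s)$. With $\chi_e=\mathbf 1[\xi_e>t]-\tau$,
\[
\bal\Hc^*_{uw}=r_u(t)-r_w(t)-\Phi_w,\qquad\Phi_w=\sum_{T\in L(u)\cap L(w)}(\chi_{Tu}-\chi_{Tw}).
\]
Open vertices satisfy $|r_v(t)-\tau d|\le\delta s+1$, so we need $\Phi_w=O(\delta s)$. If $p\le\delta^2$, the sum has at most $2\delta^2d$ terms, and the Dvoretzky--Kiefer--Wolfowitz inequality suffices.

Otherwise fix $R$, $u$ and $t$, and write $\zeta_w=\Phi_w-p(r_u(t)-\tau d)=\sum_ec_w(e)\chi_e$. On the edges at $u$ the coefficients are $c_w(Tu)=\mathbf 1[T\in L(w)]-p$. The other nonzero coefficients equal $-1$ and belong to edges at $w$. By Claim~\ref{clm:pseudo},
\[
\|c_w\|^2\le2d,\qquad|\langle c_w,c_{w'}\rangle|\le3\eta d\quad(w\ne w').
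\]
So a signed sum of $j=1/\eta$ of these vectors has squared norm at most $5jd$. By Hoeffding's inequality, $j$ given vertices all have $|\zeta_w|\ge\delta s$ with probability at most $2^jn^{-2j\delta^2/5}$. Apply Markov's inequality to the number of $j$-sets of such vertices. It shows that there are more than $n^{1-\delta^2/5}$ such vertices with probability $O_\eta(n^{-j\delta^2/5})$. We use this at the times when $\tau d$ is an integer. Between two such times, very likely $O(\log n)$ clocks ring at each vertex, so $\zeta_w$ changes by $O(\log n)\le\delta s$.

(e) By Claim~\ref{clm:pseudo}, at least $0.45n$ vertices $w\notin Su$ have $Sw\notin R$. Each of them gives $|\Tc_{uw}|/2\ge0.45d$ useful edges. So there are at least $M/5$ useful edges, and at least $M/6$ of them avoid any given set $B$ of at most $2n/K$ vertices. For an integer $t\le t_3+1$, fewer than $\tau M/12$ of the latter have clock above $t$ with probability at most $e^{-\tau M/48}\le e^{-n/(48ek)}$. For large $K$ we can take a union bound over all $B$, and (a) gives the first statement. At time $t_3$ we have $|H|\le Kn$. From then on the edges are revealed in uniformly random order, which gives the second statement.
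\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}
Let $\pi_e$ be the probability that $e\in H$, given the history. In ordinary time, call a $k$-set \emph{running} if it is not revealed and all its vertices are open. During the closing of $b$, call it running if it is not revealed and consists of $b$ and open vertices. A running set $e$ is revealed at rate $\pi_e$, and no other set is revealed. Let $\bar\pi$ be the average of $\pi_e$ over the running sets.

\begin{claim}\label{clm:prob}
A.a.s., at all moments, every running set $e$ satisfies the following.
\begin{enumerate}[(a)]
\item For $t\le t_2$, $\pi_e=(1+O(\rho))\bar\pi$, with $\rho$ as in Claim~\ref{clm:traj}(c).
\item For $t\le t_1$, $|\pi_e-\bar\pi|=O(\bar\pi\delta s/(\tau d))+o(\sigma/\log n)$.
\item For $t\le t_3$, $\pi_e=O(h_v/D)$ for each $v\in e$. Later, $\pi_e=O(|H|^{1-k})$ as long as $|H|\ge\sqrt n$.
\end{enumerate}
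\end{claim}

\begin{proof}
By Doob's maximal inequality, a.a.s.\ the conditional probability that Claim~\ref{clm:pseudo} or Claim~\ref{clm:traj} fails stays below $n^{-10k}$ at all moments. Fix such a history; all expectations below are conditional on it. Additive errors $O(n^{-9k})$ are negligible, because $\bar\pi\ge n^{-k}$.

Let $u,w$ be open and $Su,Sw$ running. Redistributing $\Hc_{uw}$ between $u$ and $w$, with the two shares keeping their sizes, gives another completion. Since $H$ is uniform,
\begin{equation}\label{eq:exchange}
|\pi_{Su}-\pi_{Sw}|=\Big|\E\Big(\mathbf 1[S\in\Hc_{uw}]\frac{\bal\Hc_{uw}}{|\Hc_{uw}|}\Big)\Big|\le\E\big((\mathbf 1[Su\in H]+\mathbf 1[Sw\in H])\rho_{uw}\big).
\end{equation}
Any two running sets $e,f$ are linked by at most $2k$ such exchanges. Indeed, for $i=1,2,\dots$ replace the $i$th open vertex of both sets by the same new open vertex $w_i$, so that both remain running. By Claims~\ref{clm:pseudo}(b) and~\ref{clm:traj}(a) there are always at least $n/5$ choices for $w_i$. As $\rho$ is small, (a) follows from \eqref{eq:exchange} and Claim~\ref{clm:traj}(c).

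For (b), average \eqref{eq:exchange} over the choice of $w_i$ at each step, inside the expectation. By (a) and Claim~\ref{clm:traj}(d), the vertices that are not exceptional contribute $O(\bar\pi\delta s/(\tau d))$. Exceptional vertices exist only if $p>\delta^2$. In that case $\rho=O_\delta(\sigma)$, so they contribute $O_\delta(n^{-\delta^2/5}\sigma)$.

For (c), let $Su\in H$ and let $Tw\in H$ be $(S,u)$-useful. The switching
\begin{equation}\label{eq:switch}
\{Su,Tw\}\longrightarrow\{Sw,Tu\}
\end{equation}
produces a completion containing $Sw$. Given $w$, it can be undone in at most $h_u$ ways. For $t\le t_3$, double counting and Claim~\ref{clm:traj}(b),(e) give
\[
\pi_{Su}\le O(1/n)\sum_{w\notin S}\pi_{Sw}+n^{-10k}.
\]
Apply this to each vertex of $e\setminus\{v\}$ in turn, and use $\sum_{f\ni v}\pi_f=h_v$. After $t_3$ the factor $O(1/n)$ becomes $O(1/|H|)$, and $h_v\le K$.
\end{proof}

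The next two claims handle the beginning and the end of the exposure. The \emph{greedy rule} takes $b=1,\dots,a$ in turn, and adds members of $\Bc_b$ in the order of their labels until $b$ has degree at least $d$.

\begin{claim}\label{clm:greedy}
The edges of $R$ meeting $A$ can be coupled with the labels of the sets meeting $A$ so that a.a.s.\ they are the output of the greedy rule.
\end{claim}

\begin{proof}
The greedy rule picks a uniform running set at each step. The closing of $A$ picks $e$ with probability proportional to $\pi_e$. Modify the latter chain to pick uniformly whenever the estimate of Claim~\ref{clm:prob}(a) fails. This changes its law by $o(1)$. There are at most $ad$ steps, so the relative entropy of the modified chain with respect to the greedy one is
\[
O(ad\rho^2)=O\big(a^2(\log n)/n+a(\log n)^2/d\big).
\]
If $d>n^{1/5}$, this is $o(1)$ and Pinsker's inequality finishes the proof.

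Let $d\le n^{1/5}$. In either chain, a step at $b$ uses another vertex that is in $A$ or already covered with probability $O(ad/n)$. Since $a^2d^2=o(n)$, a.a.s.\ this never happens. The outcomes in which it never happens are equivalent under permutations of $V\setminus A$, and both laws are invariant under these permutations.
\end{proof}

\begin{claim}\label{clm:end}
A.a.s.\ the $k$-graph $G$ revealed by time $t_3$ has the following property. Its uniform completion $H$ can be coupled with a binomial set $W$ of unrevealed $k$-sets, of density $O((\log n)/D)$, so that $\Prob(H\subset W)=1-o(1)$.
\end{claim}

\begin{proof}
A.a.s.\ $m=|H|=\Theta(n)$ and all $h_v\le K$. Let $\Nc_j$ be the set of completions with at least $c_1n-(4K+2)j$ useful hidden edges for every $(S,u)$. For a suitable $c_1=c_1(k)>0$, Claim~\ref{clm:traj}(e) shows that a.a.s.\ $\Prob(H\in\Nc_0\mid G)=1-o(1)$. Put $\mu_j(F)=\Prob(F\subset H,\ H\in\Nc_j\mid G)$. We first show that a.a.s.
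\begin{equation}\label{eq:spread}
\mu_0(F)\le(O(1)/D)^{|F|}\qquad\text{for every family $F$ of $k$-sets}.
\end{equation}

A switching \eqref{eq:switch} maps $\Nc_j$ into $\Nc_{j+1}$. Indeed, it removes two hidden edges, and each of the two new edges spoils at most $2K$ useful ones. Let $Su\notin F$, and suppose that $|F|+(4K+2)j\le c_1n/2$. Switching with useful edges outside $F$, we get
\[
\frac{c_1n}2\,\mu_j(F\cup\{Su\})\le K\sum_{w\notin S:\,Sw\notin F}\mu_{j+1}(F\cup\{Sw\}).
\]
Do this for all $k$ vertices of a set $e\notin F$. Since $\sum_{f\notin F}\mu_{j+k}(F\cup\{f\})\le m\mu_{j+k}(F)$, we obtain $\mu_j(F\cup\{e\})\le O(1/D)\mu_{j+k}(F)$. Iteration gives \eqref{eq:spread} for $|F|\le c_2n$, where $c_2=c_2(k)>0$.

For larger $F$ we count completions. Revealing an edge $e$ multiplies their number by $\pi_e$. Letting the exposure continue past $t_3$, we see from Claim~\ref{clm:prob}(c) that a.a.s.\ $G$ has at least
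\[
\prod_{\sqrt n\le i\le m}\Omega(i^{k-1})\ge e^{-O(n)}D^m
\]
completions. A completion containing $F$ is specified by a partition of $k(m-|F|)$ points into $k$-sets, so there are at most $e^{O(n)}D^{m-|F|}$ of them. This gives \eqref{eq:spread} for $|F|>c_2n$.

A measure on sets is \emph{$q$-spread} if it contains each fixed set $F$ with probability at most $q^{|F|}$. By \eqref{eq:spread}, the uniform measure $\mu$ on $\Nc_0$ is $q$-spread with $q=O(1/D)$. We use the following form of \cite[Theorem 1.6]{FKNP}. If the uniform measure on a family of sets of size at most $m$ is $q$-spread, then a binomial set $W$ of density $K_0q\log m$ contains one of them with probability at least $1-\theta$. Here $K_0$ is an absolute constant and $\theta=\theta(m)\to0$.

Let $\Fc\subset\Nc_0$ have measure $x=\mu(\Fc)>0$. The uniform measure on $\lceil1/x\rceil\le2/x$ copies of $\Fc$, placed on disjoint ground sets, is $q$-spread. Hence $W$ contains a member of $\Fc$ with probability at least
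\[
1-\theta^{x/2}\ge x(1-\sqrt\theta)\ge\mu(\Fc)-\sqrt\theta .
\]
By Strassen's theorem with deficiency \cite[Proposition 6]{Kop}, these inequalities for all $\Fc$ imply a coupling of $\mu$ and $W$ in which containment fails with probability at most $\sqrt\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
\emph{The coupling.} Generate the edges meeting $A$ by Claim~\ref{clm:greedy}, which gives (a), and attach independent clocks to them. For $e$ disjoint from $A$, let $E_e=-\log(1-U_e)$. Define the \emph{hazard} $\Lambda_e$ as the integral of $\pi_e$ over the moments so far at which $e$ was running. Reveal $e$ when $\Lambda_e$ reaches $E_e$.

The $E_e$ are independent exponential variables. So this reproduces the law of the exposure and, given the history, the excesses $E_e-\Lambda_e$ of the unrevealed sets are again independent and exponential. At time $t_3$ we stop and generate $H$ by Claim~\ref{clm:end}, letting $W$ consist of the sets with excess below a suitable $O((\log n)/D)$. The resulting $R$ is uniform.

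\medskip\noindent\emph{Thresholds.} List the vertices closed by time $t_2$ in the order of closing, and then all the others. The owner of a set is its first vertex. Let $\bar\Lambda(t)$ be the integral of $\bar\pi$ over ordinary time up to $t$. If $v\notin A$ is closed at a time $t\le t_1$, let $\Theta_v$ be $\bar\Lambda(t)$ plus the integral of $\bar\pi$ over the closing of $v$. If $v$ is open at $t_2$, let $\Theta_v=\bar\Lambda(t_2)$.

By Claim~\ref{clm:prob}(c), $\bar\pi=O(\tau p)$ in ordinary time and $\bar\pi=O(h_b/D)$ during the closing of $b$. A set runs during at most one closing. Claims~\ref{clm:traj}(b) and~\ref{clm:prob} therefore bound $\int|\pi_e-\bar\pi|$ by
\begin{itemize}
\item $O(\delta t_1\sigma)$ over ordinary time up to $t_1=2\log(1/\delta)$;
\item $O(\delta\sigma)$ over a closing at a time $t\le t_1$;
\item $\int_{t_1}^{t_2}O(\sqrt\tau\,\sigma)\,dt=O(\delta\sigma)$ between $t_1$ and $t_2$.
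\end{itemize}
After $t_2$ a set gains hazard $O((\delta s+\log n)/D)=O(\delta\sigma)$, and the sets in $W$ have excess $O(\delta\sigma)$.

Put $\hat q_v=1-e^{-\Theta_v}$ for $v\notin A$. For $v\in A$, let $\hat q_v$ be the largest label in $R\cap\Bc_v$, or $0$ if there is none. We have shown that for some $\omega=O(\delta\log(1/\delta))\sigma$, a.a.s.\ every set $e$ with owner $v$ satisfies
\begin{equation}\label{eq:bracket}
e\in R\Rightarrow U_e\le\hat q_v+\omega,\qquad e\notin R\Rightarrow U_e>\hat q_v-\omega .
\end{equation}

Call a set $e\ni v$ \emph{foreign} to $v$ if its owner $b\ne v$ is closed by time $t_2$ and $e$ is unrevealed when the closing of $b$ begins. Then \eqref{eq:bracket} holds for all sets at $v$ that are not foreign to it. Indeed, if such a set has another owner, then either that owner has the same $\Theta$ as $v$, or the set was revealed at an ordinary time $t$ with $\bar\Lambda(t)\le\Theta_v$.

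When the closing of $b$ begins, condition on the history and on the labels of all sets with earlier owners. The labels of the running sets are independent, and each is in $I$ with probability $O(\sigma)$. For $b\in A$ we use instead the unconditional independence of the labels. By Claim~\ref{clm:traj}(a), the number of sets foreign to $v$ with label in $I$ is thus a.a.s.\ dominated by a binomial variable of mean $O(n^{1-\delta^2}n^{k-2}\sigma)=o(s)$. So a.a.s.\ it is at most $\delta s$ for every $v$.

\medskip\noindent\emph{Identifying the thresholds.} We show by induction along the list that
\[
|\hat q_v-q_v|\le\omega+3\delta\sigma .
\]
With \eqref{eq:bracket} this gives (b). By the induction hypothesis, the sets foreign to $v$ with labels below $I$ are in $R$, and those with labels above $I$ are not.

Suppose that $\hat q_v>q+\omega$, where $q=q_v+3\delta\sigma$. Then all but $\delta s$ edges of $\G_q$ at $v$ belong to $R$, so $\deg_q(v)\le d+\delta s$. This contradicts \eqref{eq:linear}. Suppose that $\hat q_v<q-\omega$, where $q=q_v-3\delta\sigma$. Then all but $\delta s$ edges of $R$ at $v$ belong to $\G_q$, so $\deg_q(v)\ge d-\delta s$. This contradicts \eqref{eq:linear} again.
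\end{proof}

\section{Proof of Theorem \ref{thm:graph}}\label{sec:graph}
Let $k=2$ and $\ell=\log n$. The case $d=n-1$ is trivial, so by complementation and Theorem~\ref{thm:hit}(iii) we may assume $1\le d=O(\ell)$. Passing to subsequences, we may assume that $d=o(\ell)$ (\emph{Case I}) or $d\sim c_0\ell$ with $c_0>0$ (\emph{Case II}). Choose constants $\alpha,\eps,\beta,\delta$ in this order, each small in terms of the preceding ones and $c_0$. Implicit constants may depend on $c_0$.

Rescale the labels to $x_e=-n\log(1-U_e)$, and let $x^\pm$ correspond to $p^\pm$. Let $x_v(j)$ be the $j$th smallest label at $v$, and put
\[
j^-=d+1-\lfloor\eps d\rfloor,\qquad j^+=d+\lceil\eps\ell\rceil,\qquad w_v^\pm=x_v(j^\pm).
\]
Let $A=[2\lceil n^\alpha\rceil]$. Define $\tilde w_v$ in the same way as $w^-_v$, but with any edge of $R$ from $v$ to $A$ counted as having label $0$.

\begin{lemma}\label{lem:small}
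There are a constant $\lambda$, equal to $1+\eps$ in Case II, and a coupling in which a.a.s.:
\begin{enumerate}[(a)]
\item the edges of $R$ at each vertex of $A$ are the $d$ pairs at that vertex with the smallest labels;
\item if $u,v\notin A$ and $uv\in R$, then $x_{uv}\le\max\{d,w^+_u,w^+_v\}+\eps\ell$;
\item if $u,v\notin A$ and $uv\notin R$, then $\lambda x_{uv}\ge\min\{d,\tilde w_u,\tilde w_v\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stars of $R$ at $A$ are a.a.s.\ vertex-disjoint, by symmetry. So are the stars formed by the first $d$ pairs at these vertices. Given disjointness, both systems of stars are uniform, so we can couple them to get (a).

For $e$ disjoint from $A$, view $x_e$ as the first point of a Poisson process of rate $1/n$. Set aside its points in $[d,d+\beta\ell]$, and let $x^*_e$ be the first point once this interval is cut out. Then
\[
\min\{x^*_e,d\}\le x_e\le x^*_e+\beta\ell,\qquad x_e=x^*_e\ \text{ if }x^*_e<d .
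\]
Turn each point set aside on $uv$ into a \emph{proposal} from $u$ to $v$ or from $v$ to $u$, by a fair coin. A vertex outside $A$ is \emph{slow} if it makes fewer than $\beta\ell/4$ proposals. Vertices are slow independently, with probability $n^{-\Omega(\beta)}$. A.a.s.\ each vertex takes part in at most $\eps\ell/3$ proposals.

\medskip\noindent\emph{The exposure.} Run the exposure as in Section~\ref{sec:key}, driven by the $x^*_e$ and with hazards multiplied by $n$, but replace \eqref{eq:rule} as follows. In Case I, run until $t=\delta$ and close nothing besides $A$. In Case II, run until $\tau=\delta$ and close $v$ when $|r_v(t)-\tau d|\ge\delta^2d$. In both cases, finish by closing the slow vertices.

A vertex outside $A$ is closed with probability at most $n^{-c'}$, for some constant $c'>0$. So a.a.s., at all moments, $m=|H|=(1+o(1))\tau dn/2$ and $h_v\le(1+O(\delta))\tau d$ for all $v$. In Case II the read-$2$ bound shows that a.a.s.\ each vertex has $o(d)$ closed neighbours in $R$. Hence in that case $h_v=(1+O(\delta))\tau d$ for all open $v$.

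For an unrevealed pair $uv$, consider the switching $\{uv,ab,a'b'\}\to\{ua,ba',b'v\}$. It can be done in $(1+o(1))(2m)^2$ ways in a completion containing $uv$, and undone in $(1+o(1))2mh_uh_v$ ways in one not containing $uv$. Therefore
\begin{equation}\label{eq:rate}
n\pi_{uv}=(1+o(1))h_uh_v/(\tau d).
\end{equation}
The owner of a pair is the end that is closed first, or either end if neither is closed. If $b$ is closed at time $t$, put $\Theta_b=(1-\tau)d+\int h_b\,dt'$. If $b$ is never closed, put $\Theta_b=(1-\tau)d$ with the final value of $\tau$. A.a.s.\ all $\Theta_b=O(\ell)$. By \eqref{eq:rate}, a pair owned by $b$ has hazard at most $(1+O(\delta))\Theta_b$. In Case II it has hazard at least $(1-O(\delta))\Theta_b$ if it stays unrevealed.

\medskip\noindent\emph{Part (b) for revealed edges.} It suffices to show that $w^+_b\ge\Theta_b-O(\sqrt\delta\,\ell)$ for each closed $b\notin A$. All but $O(\sqrt\delta\,n)$ non-edges at $b$ have hazard at least $\Theta_b-O(\sqrt\delta\,\ell)$. In Case II we have just seen this. In Case I it follows from \eqref{eq:rate}, since by Markov's inequality all but $O(\sqrt\delta\,n)$ vertices $u$ have $h_u\ge(1-\sqrt\delta)\tau d$ throughout the closing of $b$. Given the history, the excesses are independent and exponential, so a.a.s.\ at most $\eps\ell/3$ of the exceptional pairs have $x^*_e\le\Theta_b$. Now add the $d$ edges at $b$, the pairs carrying proposals, and the at most two pairs to $A$ with label $O(\ell)$. In total, fewer than $j^+$ labels at $b$ are below $\Theta_b-O(\sqrt\delta\,\ell)$.

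\medskip\noindent\emph{Part (c).} In Case II, let $b$ own the non-edge $uv$, so that $x^*_{uv}\ge(1-O(\delta))\Theta_b$. We are done if $\Theta_b\ge(1-\eps/2)d$. Otherwise $b$ is closed, and all but $o(d)$ of its edges have labels at most $(1+O(\delta))\Theta_b$. Then $\tilde w_b\le(1+O(\delta))\Theta_b$, as required.

In Case I, the rate \eqref{eq:rate} in ordinary time is at most $2d$. It is at least $\eps^2d/2$ while $h_u,h_v\ge\eps d$. If this lasts until time $\delta$, then $x_{uv}\ge\eps^2\delta d/2$. Otherwise let $t$ be the first time at which, say, $h_v<\eps d$. Then $x_{uv}\ge\eps^2td/2$. At that time $v$ has at least $j^--1$ revealed edges, and those not leading to $A$ have labels at most $2td$. Counting $uv$ as well, we get $\tilde w_v\le\max\{x_{uv},2td\}$. So $\lambda=4/(\eps^2\delta)$ works.

\medskip\noindent\emph{The hidden edges.} It remains to generate $H$ so that a.a.s.\ each of its edges carries a proposal, and so has label at most $d+\beta\ell$. Give each vertex $v$ a set of $h_v$ \emph{points}, and let $\bar h=\max h_v=O(\delta\ell)$. Accept a proposal to $u$ with probability $h_u/\bar h$, and direct it to a random point of $u$. The accepted proposals of $v$ are independent uniform points outside $v$. A proposal is rejected with probability $O(\delta)$, so a.a.s.\ each vertex that is not slow has at least $\beta\ell/8\ge6\bar h$ accepted ones. We can therefore give each point six independent uniform arcs to other points, in such a way that a.a.s.\ every arc between distinct vertices is a proposal.

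A.a.s.\ the first four arcs of every point have at least three distinct ends. The random graph in which each vertex chooses three neighbours is a.a.s.\ Hamiltonian \cite{BF}. So these arcs a.a.s.\ contain a perfect matching of the points. Let $\Mc$ be a uniformly chosen one, or an independent uniform pairing if there is none. By symmetry, $\Mc$ is a uniform pairing.

Let $\Cc$ be the set of pairs of $\Mc$ that form loops, or are parallel to an edge of $G$ or to another pair. Call a pairing \emph{proper} if it has no such pairs. A uniform proper pairing yields a uniform completion. Since $\E|\Cc|=O(\ell^2)$, we may assume $|\Cc|\le\ell^3$.

We remove $\Cc$ using the last two arcs of each point. From each point covered by $\Cc$ grow a tree, one generation at a time. Follow both arcs from each leaf. If an arc ends in a pair of $\Mc\setminus\Cc$ not met before in any tree, make the other point of that pair a new leaf. Stop when a generation has at least $n^{0.6}$ leaves. An arc fails with probability at most $n^{-0.3}$. By Markov's inequality, a.a.s.\ every generation of every tree is at least $3/2$ times as large as the preceding one. Then a.a.s., for each pair $\{y,y'\}\in\Cc$, some arc from a leaf of the tree of $y$ hits a leaf of the tree of $y'$. This gives disjoint paths
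\[
y,a_1,b_1,\dots,a_j,b_j,y',\qquad a_ib_i\in\Mc\setminus\Cc,\quad2\le j=O(\ell),
\]
whose other steps are arcs. Replace the pairs $yy',a_1b_1,\dots,a_jb_j$ by $ya_1,b_1a_2,\dots,b_jy'$.

Condition on $\Cc$ and on the lengths of the paths. By symmetry, $\Mc$ is still uniform among the pairings with this $\Cc$, and the $a_ib_i$ are uniformly chosen distinct oriented pairs of $\Mc\setminus\Cc$. Each of the $O(\ell^4)$ new pairs has a random end, so the result is a.a.s.\ proper.

Conversely, a proper pairing arises in at most $B=(2m)^{\sum(j-1)}$ ways, since the first and last new pair of each path are determined. If it has no edge between two vertices touched by $\Cc$, then almost all choices of the other pairs are valid, for the same reason as above. It then arises in $(1-o(1))B$ ways. By \eqref{eq:rate}, almost all proper pairings have no such edge. So the result is within total variation distance $o(1)$ of a uniform proper pairing, and we couple $H$ to it.
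\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Outside $A$, select the $|A|/2$ vertices with the smallest $w^-$ (\emph{early}) and the $|A|/2$ vertices with the largest $w^+$ (\emph{late}). We first record the typical picture.

In Case I put $f(y)=dn^{-y/(d+1)}$, and note that $f(y)\gg f(y')$ for constants $y<y'$. Binomial tail estimates give
\[
\Prob(x_v(j)\le f(y))=n^{-yj/(d+1)+o(1)},\qquad\Prob(w^+_v\ge y\ell)=n^{-y+O(\eps\log(1/\eps))}
\]
for $d/2\le j\le d+1$ and $1/10\le y\le2$. Hence a.a.s.\ $x^-\le f(1-o(1))$, and $x^+\ge(1-o(1))\ell$ because of isolated vertices. Also a.a.s.\ all $w_v^+=\Theta_\eps(\ell)$, and unselected vertices have
\[
w^-_v\ge f(1-\alpha/2),\qquad w^+_v\le(1-\alpha/2)\ell .
\]
In this case put $w_*=f(1/2)$ and $w^*=\ell/10$.

In Case II put $\varphi(y)=y-1-\log y$, and let $y_-<1<y_+$ be the roots of $c_0\varphi(y)=1$. For $j=\Theta(\ell)$, the tail of $x_v(j)$ beyond $yj$ has probability $e^{-j\varphi(y)+o(\ell)}$. Hence a.a.s.\ $x^\pm\sim y_\pm d$, all $w^\pm_v/d$ lie in $[y_--O(\eps),y_++O(\eps)]$, and unselected vertices have
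\[
w^-_v\ge(y_-+\Omega(\alpha))d,\qquad w^+_v\le(y_+-\Omega(\alpha))d .
\]
In this case put $w_*=(1-\alpha^{1/3})d$ and $w^*=(1+\alpha^{1/3})d$. Since $\varphi(2-y)<\varphi(y)$ for $y<1$ and $\varphi(1/y)<\varphi(y)$ for $y>1$, we have
\begin{equation}\label{eq:skew}
2-y_-<y_+,\qquad1/y_+>y_- .
\end{equation}

In both cases, fix $K_1$ such that a.a.s.\ all $w^+_v\le K_1\ell$, and call a pair \emph{light} if its label is at most $4K_1\ell$. Call $v$ \emph{typical} if $x_v(j^--1)\ge w_*$ and $x_v(j^+)\le w^*$. This fails with probability at most $n^{-5\alpha}$, even if one given pair at $v$ is ignored. A typical vertex has $w_*\le w^-_v$ and $w^+_v\le w^*$ whatever the label of the ignored pair.

A.a.s.\ the selected vertices have $w^-$ or $w^+$ in the corresponding tail of probability $n^{2\alpha-1}$. In particular, early vertices have $w^-<w_*$ and late ones have $w^+>w^*$. Light degrees are a.a.s.\ $O(\ell)$, and the labels at two vertices are independent apart from their common pair. First moment bounds therefore give a.a.s.:
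\begin{itemize}
\item the vertices of $A$ are typical;
\item a light neighbour of a selected vertex or of a vertex of $A$ is typical once their common pair is ignored;
\item the selected vertices and the vertices of $A$ are at mutual distance at least three in the light graph;
\item early vertices have $w^+\le w^*$ and late ones have $w^-\ge w_*$.
\end{itemize}
For the last item we also use Harris's inequality: a small $w^-_v$ and a large $w^+_v$ are negatively correlated.

Pair the selected vertices with the vertices of $A$ by a fixed rule. Let $v$ be early and paired with $b\in A$. Consider the pairs from $v$, and those from $b$, to the unselected vertices outside $A$. Let $\omega_v$ and $\omega_b$ be the $j^-$th smallest $U$-labels in these two families. To the first family apply the increasing bijection of $[0,1]$ that takes $\omega_v$ to $\omega_b$ and is linear on either side of $\omega_v$. To the second apply its inverse. Do the same for late vertices, using $j^+$. Given an order statistic, the other labels are uniform on either side of it. So for a fixed selection this operation preserves the law of the labels.

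Now interchange the names within each pair $(v,b)$. Each early name keeps its $w^-$ and has $w^+\le w^*$, and each late name keeps its $w^+$ and has $w^-\ge w_*$. A light neighbour has only one light label changed, so it is not selected. Labels that were not light stay above $2K_1\ell$ and affect nothing. Thus the selection is unchanged, Lemma~\ref{lem:surgery} applies, and the estimates for $x^\pm$ remain valid for the new labels.

We must check that edges of $R$ have new labels at most $x^+$, and non-edges at least $x^-$. We use the old names. For pairs meeting $A$ this holds because Lemma~\ref{lem:small}(a) is still true. For pairs of unselected vertices outside $A$ it follows from Lemma~\ref{lem:small}(b),(c) and the bounds above, since the neighbours of $A$ have $\tilde w\ge w_*$. Pairs that are not light are non-edges with large labels. For light pairs at a selected vertex $v$, paired with $b$, Lemma~\ref{lem:small} gives the following bounds on the new labels, up to factors $1+o(1)$.
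\[
\begin{array}{c|c|c}
&\text{edges: at most}&\text{non-edges: at least}\\\hline
v\text{ early}&2w^*-w^-_v+\eps\ell&w_*/\lambda\\
v\text{ late}&w^*+\eps\ell&(w^+_b/w^+_v)\,w_*/\lambda
\end{array}
\]
In Case I the bounds for edges are below $\ell/2<x^+$, and those for non-edges are at least a constant times $f(1/2)\gg x^-$. In Case II they are at most $(2-y_-+O(\alpha^{1/3}))d$ and at least $(1/y_+-O(\alpha^{1/3}))d$, respectively. By \eqref{eq:skew} this completes the proof.
\end{proof}

\section{Concluding Remarks}\label{sec:concluding}
The couplings of Theorem~\ref{thm:sharp} for two degrees can be attached to the same labels. Hence $\R(n,d_1)\subset\R(n,d_2)$ can be arranged a.a.s.\ whenever $d_1^*,d_2^*\ge C\log n$ and $d_2-d_1\ge3\sqrt{d_2\log n}$.

For $k\ge3$ and $1\le d\le C\log n$, our argument gives the upper inclusion up to a constant factor: $\R(n,d)\subset\G_q$ a.a.s.\ for some $q=O((\log n)/D)$. To see this, take $A=\emptyset$ and $t_2=0$, and use only the second condition in \eqref{eq:rule}. All but $O(d^2)$ edges are then useful for any given $(S,u)$, so Claims~\ref{clm:traj}(a),(b),(e), \ref{clm:prob}(c) and~\ref{clm:end} hold with the same proofs. They bound all hazards, and the density of $W$, by $O((\log n)/D)$.

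We have not reached the hitting times in this range. There the upper inclusion for $d=1$ is already Kahn's theorem on Shamir's problem \cite{Kahn}, and the way the hidden edges are generated in Section~\ref{sec:graph} is special to graphs. There is also a narrow gap between parts (iii) and (iv) of Theorem~\ref{thm:hit}. We expect the obstruction in (iv) to be the only one.

\begin{conjecture}
Let $k\ge3$ and $1\le d^*\ll n^2/\log n$. Then $\R(n,d)$ can be coupled with the process so that a.a.s.\ $\G^-\subset\R(n,d)\subset\G^+$.
\end{conjecture}

\end{document}
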